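\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\T}{\mathbb T}\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Res}{\operatorname{Res}}
\newcommand{\negl}{\mathrm{negl}}

\begin{document}
\title[Generic analytic symplectic cocycles]{Simple spectrum and domination for generic one-frequency analytic symplectic cocycles}
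\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every irrational frequency and every $d$, an open and dense set of analytic quasi-periodic $\Sp(2d,\R)$-cocycles has simple Lyapunov spectrum and a dominated splitting into lines and planes. Each plane has nonzero degree, equal in absolute value to the corresponding acceleration, so the splitting cannot be refined. Wang, Xu and Zhou proved generic simplicity for $d=2$ under a regularity hypothesis. We remove the hypothesis, and show that it is itself generic.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about linear cocycles is how much hyperbolicity a small perturbation can create. We study it for quasi-periodic cocycles $(\alpha,A)$, where $\alpha\in\R\setminus\Q$ and $A:\T\to G=\Sp(2d,\R)$. Put $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$. The Lyapunov exponents $L_1\ge\dots\ge L_{2d}$ are defined by
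$$L^k(A)=L_1+\dots+L_k=\lim_{n\to\infty}\frac1n\int_\T\log\|\Lambda^kA_n(x)\|\,dx .$$
One may ask for a positive exponent, for simple spectrum (all exponents distinct), or for gaps in the spectrum that are uniform, that is, for a dominated splitting.

The answers depend on the base dynamics, the regularity and the group. For random products, simplicity follows from Zariski density \cite{GM}. In the $C^0$ topology, the Oseledets splitting is generically trivial or dominated \cite{BV}. Bochi \cite{Bo} proved that over minimal diffeomorphisms the only obstruction to $C^0$-density of domination, for general linear cocycles of dimension at least three, is topological. Analytic cocycles over a rotation admit no localized perturbations. Here positive exponents are dense by Avila \cite{A09} for $d=1$ and Xu \cite{Xu} for all $d$. For complex cocycles, Avila, Jitomirskaya and Sadel \cite{AJS} showed that the Oseledets splitting is generically trivial or dominated. They shift the phase into the complex domain, which is not allowed in a real group.

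\subsection{Main results}
We give $C^\omega(\T,G)$ the usual inductive limit topology. The following question of Avila is recorded in \cite{WXZ}, together with a Hermitian-symplectic version that we do not treat.

\begin{problem}
Is simple Lyapunov spectrum open and dense in $C^\omega(\T,\Sp(2d,\R))$?
\end{problem}

Write $L^k(A,y)=L^k(A(\cdot+iy))$. The accelerations \cite{A15,AJS} are
$$\omega^k(A)=\lim_{y\to0^+}\frac{L^k(A,y)-L^k(A)}{2\pi y}.$$
They satisfy $\omega^k=\omega^{2d-k}\ge0$ and $\omega^0=0$. The cocycle is \emph{$k$-regular} if $\omega^k=0$. Wang, Xu and Zhou \cite{WXZ} proved that simple spectrum is open and dense among the $\Sp(4,\R)$-cocycles with $\omega^1\omega^2=0$. They left open the irregular case and the case $d\ge3$. We settle both, and we also determine which gaps of the generic spectrum are dominated.

\begin{theorem}\label{main}
Let $\alpha\in\R\setminus\Q$ and $d\ge1$. There is an open and dense set $\mathcal O\subset C^\omega(\T,\Sp(2d,\R))$ such that every $A\in\mathcal O$ has the following properties.
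\begin{enumerate}
\item The Lyapunov spectrum is simple.
\item $\omega^k\omega^{k+1}=0$ for all $k$. Hence $A$ has an analytic dominated splitting into lines and planes, with one plane $E_k$, carrying $L_k$ and $L_{k+1}$, for each $k$ with $\omega^k>0$.
\item Each $E_k$ is orientable, $A$ preserves its orientation, and $\omega^k=|\deg A|_{E_k}|$.
\end{enumerate}
\end{theorem}

The degree is that of the loop in $\mathrm{GL}^+(2,\R)$ representing $A|_{E_k}$ in any frame. For $d=2$, item (2) says that the hypothesis of \cite{WXZ} is generic. Since analytic maps are dense and domination is open, we also get:

\begin{corollary}
For $0\le r\le\infty$, an open and dense set of cocycles in $C^r(\T,\Sp(2d,\R))$ has a dominated splitting into bundles of dimension at most two. In particular, for $d\ge2$, domination is dense in every homotopy class.
\end{corollary}

\begin{remark}
The splitting is optimal. A plane of nonzero degree has no continuous invariant line field, and this persists under $C^0$ perturbations. Such planes occur, for instance, near $\operatorname{diag}(2R_x,\frac12R_x)$, where $R_x$ is the rotation by $2\pi x$. The accelerations are optimal too. Xia and Xu \cite{XX} proved that $\omega\ge|\deg|$ in $\SL(2,\R)$, and that equality in nonzero degree characterizes the premonotonic cocycles of \cite{AK}. So a generic symplectic cocycle is a direct sum of scalar cocycles and scalar multiples of premonotonic $\SL(2,\R)$-cocycles.
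\end{remark}

For $d=1$ and degree zero, Theorem \ref{main} is the density of uniform hyperbolicity. That case is due to Y. Wang and J. Xu \cite{WX}, who prove it also in $C^r$ and on a fixed strip. See \cite{GJY} for Schr\"odinger cocycles.

\subsection{Difficulties and ideas of the proof}
\subsubsection{Simplicity}
Without domination one cannot isolate a multiple exponent and perturb it. We argue by volume instead. Cocycles that are rational in $e^{2\pi ix}$ carry a symplectic form which does not depend on the frequency. At each frequency $p/q$ they form an integrable system. For $q=1$ this is the multiplicative Hitchin system \cite{HM,EP}, and we linearize it in the classical way \cite{Gr,BNR}. As $p/q\to\alpha$, a multiple exponent that is not covered by \cite{A09,Xu} confines the action variables to a null set. This contradicts the fixed total volume.

\subsubsection{Domination}
A gap with $\omega^k>0$ has $2\omega^k$ critical points, where the unstable and stable flags are tangent; compare \cite{HS}. A resonance between two of them may push both off the real axis, which lowers $\omega^k$. This mechanism opens gaps in \cite{GS11} and \cite{WX}. In \cite{WX} it is used with signs attached to the critical points, and repeated returns at Liouville scales are treated by a different method from ours. In dimension two the signs can obstruct it. The new point in higher dimension is that a critical point of the \emph{next} gap, placed between the two, reverses the sign of their interaction. Sections \ref{scrit} and \ref{smove} produce such triple resonances for every irrational $\alpha$.

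\section{Preliminaries}

\subsection{Continued fractions}
If $q'<q$ are consecutive denominators of $\alpha$, then $\frac1{2q}\le\|q'\alpha\|\le\frac1q$, and $\|n\alpha\|\ge\frac1{2q}$ for $0<|n|<q$. Any $q$ consecutive points of an orbit are $2/q$-dense. The Denjoy--Koksma inequality says that $|\sum_{0\le j<q}f(x+j\alpha)-q\int f|\le\operatorname{Var}f$.

\subsection{Acceleration and dominated splitting}
\begin{theorem}[\cite{AJS}]\label{ajs}
For analytic $\mathrm{GL}(m,\C)$-cocycles, $L^k$ is jointly continuous in the frequency and the cocycle at every irrational frequency. At such a frequency $L^k(A,y)$ is convex and piecewise affine in $y$, and $\omega^k$ is upper semicontinuous with values in a discrete set. If $L_k>L_{k+1}$, then $\omega^k\in\Z$, and $A$ is $k$-dominated if and only if $L^k(A,y)$ is affine near $0$. Dominated bundles depend holomorphically on the phase and on $A$.
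\end{theorem}

\begin{theorem}[\cite{A09,Xu}]\label{pos}
For $\alpha\notin\Q$ and $r\ge1$, the cocycles with $L_1>0$ are dense in $C^\omega(\T,\Sp(2r,\R))$.
\end{theorem}

\subsection{The avalanche principle}
If $u\otimes s$ is the best rank one approximation of a matrix, we call the vector $u$ its \emph{output} and the covector $s$ its \emph{input}.

\begin{lemma}[\cite{GS01,DK}]\label{ap}
Let $\sigma_2(g_i)\le\kappa\|g_i\|$ and $\|g_{i+1}g_i\|\ge\epsilon\|g_{i+1}\|\|g_i\|$, where $\kappa/\epsilon^2$ is small. Then $g=g_n\cdots g_1$ satisfies $\|g\|\ge(\epsilon/2)^n\prod\|g_i\|$. Moreover $g/\|g\|$ is $O(\kappa/\epsilon^2)$-close to a rank one matrix with the output of $g_n$ and the input of $g_1$.
\end{lemma}

\section{Simplicity of the Lyapunov spectrum}

\begin{theorem}\label{simple}
Simple spectrum is open and dense in $C^\omega(\T,G)$.
\end{theorem}

Openness follows from Theorem \ref{ajs}. Suppose that density fails. The number of distinct exponents is lower semicontinuous, so it is constant and less than $2d$ on some nonempty open set $\mathcal U$.

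Call a multiple exponent \emph{elliptic} if its Oseledets space is a bundle of a (possibly trivial) dominated splitting, and either the exponent is $0$, or the bundle is an orientable plane whose orientation is preserved. \emph{No cocycle in $\mathcal U$ has an elliptic exponent.} Indeed, in an analytic frame the block would be symplectic, or a positive scalar times an $\SL(2,\R)$-cocycle. We could perturb it by Theorem \ref{pos}, changing the dual block accordingly in the second case, and gain an exponent.

\subsection{Rational cocycles}
Put $u=e^{2\pi iz}$. A function of $u$ is called real if it is real on $|u|=1$.

\begin{lemma}
$\mathcal U$ contains a nonconstant rational map whose poles $u_1,\dots,u_{2n}\in\C^*$ have distinct moduli and are simple, with residues of rank one.
\end{lemma}
\begin{proof}
Let $A\in\mathcal U$ be holomorphic near a closed symmetric annulus $\mathbb A$. Over any field, $\Sp(2d)$ is generated by the upper and lower block unipotent matrices. Hence $A=\prod_j(I+f_jv_jv_j^TJ)$, where $J$ is the symplectic matrix, $v_j\in\R^{2d}$, and the $f_j$ are real and meromorphic near $\mathbb A$. We may assume that they have no poles on $\partial\mathbb A$.

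By Runge's theorem there are real rational $\tilde f_j$ such that $\tilde f_j-f_j$ is holomorphic and small on $\mathbb A$, and vanishes to high order at all poles of all $f_l$ in $\mathbb A$. The poles of the $\tilde f_j$ outside $\mathbb A$ can be taken simple, in $\C^*$, and all of different moduli. The new product is holomorphic on $\mathbb A$, and is close to $A$ by the maximum principle.
\end{proof}

Let $\mathcal Q$ be the variety of rational maps $\mathbb P^1\to G_\C$ with exactly these poles, all simple and of rank one. At $u_i$ the elementary divisors have orders $-1,0,\dots,0,1$. The lattices of this type form an orbit of dimension $2d$ in the affine Grassmannian, and $\mathcal Q$ is a principal $G_\C$-bundle over an open subset of the product of these orbits (see \cite{HM,EP}). So $\mathcal Q$ is smooth and irreducible, of dimension $\dim G+4dn$. Its tangent vectors have the form $\delta A=YA-AX$ near each $u_i$, with $X,Y$ holomorphic in the Lie algebra $\mathfrak g_\C$. Its real points in $\mathcal U$ form a nonempty manifold, in which proper subvarieties are null.

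Consider tangent vectors that fix the conjugacy classes of $A(0)$ and $A(\infty)$. They have the same form near $s=0,\infty$, with $X(s)=Y(s)$. Put $\eta=A^{-1}\delta A$ and
$$\Omega(\delta_1,\delta_2)=\sum_{s\in\{0,\infty,u_1,\dots,u_{2n}\}}\Res_s\tr(X_1\eta_2)\frac{du}u .$$
At each $s$ we have
$$\tr(\eta_1\eta_2)+\tr(X_1\eta_2)+\tr(X_2\eta_1)=\tr(Y_1Y_2-X_1X_2),$$
and the right side contributes no residue. Taking $\delta_1=0$ shows that $\Omega$ is well defined. The residue theorem shows that $\Omega$ is skew, and that constant conjugations lie in its kernel.

\subsection{Spectral curves}
Let $q$ be $1$ or a prime, and let $\zeta=e^{2\pi ip/q}$ be primitive. Put $M(u)=A(\zeta^{q-1}u)\cdots A(u)$, so that $M(\zeta u)A(u)=A(u)M(u)$. All exterior powers of $M$ have at most simple poles. Hence, with $w=u^q$,
$$P_A(\lambda,w)=\det(\lambda-M(u))\prod_{|u_i|<1}\Big(1-\frac{u_i^q}w\Big)(1-\bar u_i^qw)=\sum_{k=0}^{2d}\sum_{j=-n}^nc_{kj}\lambda^{2d-k}w^j .$$
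We have $c_{kj}=c_{2d-k,j}$, and $c_{k,-j}=\bar c_{kj}$ for real $A$. The coefficients on the boundary of $\square=[0,2d]\times[-n,n]$ depend only on the spectra of $A(0)$ and $A(\infty)$. The interior coefficients give $g=d(2n-1)$ parameters.

The curve $C=\{P_A=0\}\subset\mathbb P^1\times\mathbb P^1$ has the involution $\sigma(\lambda,w)=(1/\lambda,w)$. Call $A$ \emph{admissible} if $C$ is smooth and unramified over $w=0,\infty,u_i^q$. Then $C$ and $C/\sigma$ have genera $(2d-1)(2n-1)$ and $(d-1)(2n-1)$. So $\mathcal P=\ker(1+\sigma)\subset\operatorname{Jac}C$ has dimension $g$.

\begin{lemma}
For $q=1$ and for all large primes $q$, a generic $A\in\mathcal Q$ is admissible.
\end{lemma}
\begin{proof}
One example suffices. Take $A=D(I+f(u)vv^TJ)$, where the diagonal matrix $D$ and the vector $v$ are generic, and $f$ has simple poles at the $u_i$. For $q=1$ the curve is $f(u)=\phi(\lambda)$, where $\phi$ is rational of degree $2d$ with simple poles. After adding a generic constant to $f$, the functions $f$ and $\phi$ share no critical value, and $f(0),f(\infty)$ are not critical values of $\phi$. So $A$ is admissible.

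Normalize the coefficient of $\lambda^{2d}$ to be $\prod(w-u_i^q)$, and call the resulting polynomial $P^{(q)}$. Non-admissible polynomials form an algebraic set defined over $\Q$. So some integer polynomial $\Delta$ in the coefficients vanishes on this set but not at $P^{(1)}$. Let $\mathcal R\subset\C$ be the ring generated by the $u_i$, the coefficients of $A\prod(u-u_i)$, and $1/\Delta(P^{(1)})$. For all large primes $q$, some prime ideal of $\mathcal R[\zeta]$ contains $q$. Modulo this ideal $\zeta\equiv1$ and $M\equiv A^q$, so the coefficients of $P^{(q)}$ are the $q$-th powers of those of $P^{(1)}$. Thus $\Delta(P^{(q)})\equiv\Delta(P^{(1)})^q\not\equiv0$.
\end{proof}

A variation $\delta$ of the interior coefficients defines a holomorphic $\sigma$-odd differential on $C$,
$$\beta_\delta=\delta\log\lambda\,\frac{dw}w=-\frac{\delta P\,dw}{w\lambda\,\partial_\lambda P}.$$

\begin{lemma}\label{prym}
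Let $A^0$ be admissible. Let $\mathcal F\subset\mathcal Q$ consist of the maps with the same polynomial $P$ and the same spectra at $0$ and $\infty$. There is a holomorphic map $\mathcal N:\mathcal F\to\mathcal P$ whose fibres are $G_\C$-conjugacy classes. For $A\in\mathcal F$, each vector $\xi$ in the Lie algebra of $\mathcal P$ equals $d\mathcal N(V)$ for some $V$ tangent to $\mathcal F$ at $A$ that satisfies
\begin{equation}\label{omega}
\Omega(V,\delta)=\pm q^{-1}\langle\xi,\beta_\delta\rangle ,
\end{equation}
where the bracket is the Serre pairing.
\end{lemma}
\begin{proof}
The eigenlines of $M$ form a line bundle $L_A$ on the smooth curve $\tilde C=\{P(\lambda,u^q)=0\}$. At a pole of $M$, one eigenvalue has a simple pole and one a simple zero. The residues of $M^{\pm1}$ have rank one, and the other eigenvalues are distinct. So $M$ is holomorphically diagonalizable there. As usual for smooth spectral curves \cite{BNR}, the direct image of $L_A^*$ on the $u$-line is then the trivial bundle $(\C^{2d})^*$. Also, the symplectic pairing of $L_A$ with $\sigma^*L_A$ vanishes exactly on the ramification divisor.

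The matrix $A$ lifts $u\mapsto\zeta u$ meromorphically to $L_A$. The divisor of this lift is the part of $\operatorname{div}\lambda$ over the $u_i$, which does not depend on $A\in\mathcal F$. So $\Z/q$ acts on $L_A\otimes L_{A^0}^{-1}$. It acts trivially on the fibres over $0$ and $\infty$, because the spectra agree. Hence this bundle descends to a bundle $\mathcal N(A)$ on $C$. The symplectic pairing shows that $\mathcal N(A)\in\mathcal P$. If $\mathcal N(A)=\mathcal N(A')$, taking direct images gives a constant conjugacy between $A$ and $A'$. Since $C$ is irreducible, the conjugacy is unique up to a scalar, and can be taken symplectic.

Represent a $\sigma$-odd class in $H^1(C,\mathcal O)$ by an odd meromorphic function $\xi$ near $w=\infty$. Let $\Xi(u)\in\mathfrak g_\C$ act as $\xi$ on the eigenlines, so that $\Xi(\zeta u)A=A\Xi$. Let $X$ be the polynomial part of $\Xi$ at $\infty$, and put $V=X(\zeta u)A-AX$. Near $\infty$ the same formula holds with the holomorphic matrix $X-\Xi$. So $V$ is tangent to $\mathcal F$. It moves the eigenlines by $I+\epsilon X$ away from $\infty$ and by $I+\epsilon(X-\Xi)$ near $\infty$. Hence $d\mathcal N(V)=\pm\xi$.

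The residue theorem gives $\Omega(V,\delta)=-\Res_\infty\tr(\Xi\eta)\,du/u$. Finally,
$$\sum_{j=0}^{q-1}\tr(\Xi\eta)(\zeta^ju)=\tr(\Xi M^{-1}\delta M)=\sum_{\text{sheets}}\xi\,\delta\log\lambda ,$$
and \eqref{omega} follows.
\end{proof}

\subsection{A volume estimate}
Fix fractions $p/q\to\alpha$ with $q$ prime and large. By Lemma \ref{prym}, the generic fibres of $A\mapsto P_A$ have dimension at most $\dim G+g$. The target has dimension $g+2d=\dim\mathcal Q-\dim G-g$, so this map is generically a submersion.

Choose a real $A^0\in\mathcal Q\cap\mathcal U$ that is admissible and a point of submersion for $q=1$ and for all our $q$. We may assume that the eigenvalues of $A^0(0)$ have distinct moduli. Among the real maps with the same spectrum at $0$, take a small semialgebraic analytic disc $\Sigma\ni A^0$ of dimension $2g$, transverse to the conjugacy classes, with $\overline\Sigma\subset\mathcal U$. Being semialgebraic, it meets each class in a bounded number of points. For each $q$, almost every point of $\Sigma$ is admissible and a point of submersion. At such points, by \eqref{omega}, $\Omega|_\Sigma$ is nondegenerate and the fibres of $A\mapsto P_A$ are Lagrangian.

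A real curve $C$ has the involution $\iota(\lambda,w)=(\bar\lambda,1/\bar w)$. The Lie algebra of the real points $\mathcal P(\R)$ is the $g$-dimensional space of $\iota$-even, $\sigma$-odd classes in $H_1(C,\R)$. Let $R=e^{Kq}$ with $K$ large. By Rouch\'e's theorem, for $A\in\Sigma$ the part of $C$ outside the box $R^{-1}\le|\lambda|,|w|\le R$ consists of discs.

Apply Hardt's triviality theorem \cite{Ha}, with the coefficients and $R$ as parameters. We obtain integer cycles $\gamma_1,\dots,\gamma_g$ inside the box that form a basis of this Lie algebra and depend semialgebraically on the parameters. The family does not depend on $q$. Put
$$\vartheta=q^{-1}(\log|\lambda|\,d\arg w-\log|w|\,d\arg\lambda),\qquad a_i=\oint_{\gamma_i}\vartheta .$$
Let $S_q\subset\R^g$ be the set of vectors $(a_i)$ coming from admissible $A\in\Sigma$.

\begin{proposition}\label{vol}
The measure of $S_q$ is bounded below, independently of $q$.
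\end{proposition}
\begin{proof}
The map $\mathcal N$ sends each fibre in $\Sigma$ into $\mathcal P(\R)$ with bounded multiplicity. The group $\mathcal P(\R)$ is the fixed set of two commuting involutive automorphisms of a torus of fixed dimension, so it has boundedly many components. Under the Serre pairing, the lattice of the Jacobian is the period lattice. Let $c\in\R^g$ denote the interior coefficients. Integrating along the fibres and using \eqref{omega}, we get
$$0<\int_\Sigma|\Omega^g|\le C\int_{c(\Sigma)}\Big|\det\Big(q^{-1}\oint_{\gamma_i}\beta_{\partial/\partial c_j}\Big)\Big|\,dc .$$
These periods are imaginary, because $\iota^*\beta=-\bar\beta$. Since $q\,d\vartheta=\Im(d\log\lambda\wedge d\log w)$, the integrand is $|\det\partial a/\partial c|$ almost everywhere.

Parametric integrals of sums of products of semialgebraic functions and their logarithms are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{CM,DMM}. So the fibres of $c\mapsto a$ have a uniformly bounded number of isolated points. The area formula now bounds the right side by $C|S_q|$.
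\end{proof}

\subsection{Proof of Theorem \ref{simple}}
Pass to a subsequence along which the arguments of the boundary coefficients converge. In the coordinates $(q^{-1}\log|\lambda|,q^{-1}\log|w|,\arg\lambda,\arg w)$ the cycles $\gamma_i$ are bounded. They also have bounded length, since their semialgebraic complexity is bounded. So the sets $S_q$ are uniformly bounded. We show that their limit points form a null set. This gives $|S_q|\to0$, contrary to Proposition \ref{vol}.

\smallskip\noindent\textbf{Step 1: The limit data.}
Let $A^{(q)}\in\Sigma$. Along a subsequence, $A^{(q)}\to A\in\mathcal U$ and $q^{-1}\log|c_{kj}|\to v_{kj}\in[-\infty,\infty)$. The concave envelope $v$ of the $v_{kj}$ defines a lattice subdivision of $\square$, symmetric under $j\mapsto-j$ and $k\mapsto2d-k$. All boundary lattice points are vertices, by our assumptions on moduli.

The terms of $P$ on an edge of lattice length $l$ form, up to a monomial, a polynomial of degree $l$ in one monomial. The \emph{data} of the sequence are the heights $v$ at the vertices, the limit arguments of the coefficients at the vertices, and the limit arguments of the roots of the edge polynomials.

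At a limit point of the rescaled curves, at least two monomials have maximal exponential size. Either the maximal monomials span a $2$-cell, or they lie on an edge. In the second case the argument of the corresponding monomial is that of a root of the edge polynomial. So the cycles converge, along a subsequence, to rectifiable cycles in a polyhedron $\Gamma$. This polyhedron has one torus for each $2$-cell and finitely many cylinders for each edge, and $d\vartheta$ vanishes on each piece.

Therefore $\lim a_i$ is the integral of $\vartheta$ over a polygon in $\Gamma$ whose corners are affine functions of the data, taken from a countable list. So $\lim a_i$ is one of countably many quadratic polynomials in the data, the arguments being lifted to $\R$. It suffices to show that the data lie in countably many affine spaces of dimension less than $g$.

\smallskip\noindent\textbf{Step 2: Counting parameters.}
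The boundary data are fixed. Give each symmetry orbit of interior lattice points the weight $1$ if it lies on the axis $j=0$, and $2$ otherwise. The total weight is $g$. Symmetric cells carry the same data, and we count as follows.
\begin{itemize}
\item An orbit of vertices contributes at most its weight.
\item An edge of length $l$ that is not contained in the axis contributes at most $l-1$, since the product of the roots is determined by the endpoints. The orbits of its inner points have total weight at least $l-1$.
\item An edge of length $2r$ on the axis, centred at $(d,0)$, contributes at most $r$, since its polynomial is real. Its inner points have weight $r$.
\item Any other edge on the axis contributes at most the number of pairs of nonreal limit arguments, which is at most $l/2$. Its inner points have weight $l-1$.
\item Inner points of $2$-cells contribute nothing.
\end{itemize}

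\smallskip\noindent\textbf{Step 3: The multiple exponent.}
For small $|y|$, the function $q^{-1}\log|\sum_jc_{kj}e^{2\pi ijq(x+iy)}|$ of $x$ converges in measure to $\max_j(v_{kj}-2\pi jy)$. The Newton polygon of a polynomial gives the moduli of its roots up to bounded factors. So continuity in the frequency yields
$$L^k(A,y)=\max_{j\in[-n,n]}\big(v(k,j)-2\pi jy\big).$$
Since $A\in\mathcal U$, we have $L_k=L_{k+1}$ for some $k$. Then $(k,0)$ lies inside a $2$-cell or inside an edge $[a,b]$ on the axis. In the first case the count is less than $g$.

In the second case $\omega^a=\omega^b=0$, and the block $L_{a+1}=\dots=L_b$ is dominated. The count is again less than $g$, unless the edge is central, or has length $2$ and nonreal arguments. In the latter case $M$ has nonreal eigenvalues on the corresponding plane of $(p/q,A^{(q)})$, at every real phase. This defines an invariant orientation, and by continuity of dominated splittings the plane of $(\alpha,A)$ has one too. In both exceptional cases the exponent is elliptic, which is impossible in $\mathcal U$.\qed

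\section{Critical points}\label{scrit}

Let $\mathcal O$ be the set of cocycles with simple spectrum near which all accelerations are constant. It is open, and it is dense by Theorems \ref{ajs} and \ref{simple}. Fix $A_*\in\mathcal O$. From now on $L_k$, $L^k$ and $\omega^k$ refer to $A_*$, and $\gamma=\min_k(L_k-L_{k+1})$.

Choose $h>0$ such that $A_*$ is holomorphic near $|\Im z|\le2h$, with $L^k(A_*,y)$ affine and the spectrum simple for $0\le y\le2h$. For real $A$ close to $A_*$ on this strip, the slopes at $0^+$ and at $h$ are unchanged. By convexity,
\begin{equation}\label{robust}
L^k(A,y)=L^k(A)+2\pi\omega^k|y|\ \text{ and }\ A(\cdot+iy)\text{ is $k$-dominated},\qquad0<|y|\le h .
\end{equation}

\subsection{Conventions}
Every object below is a sequence, and limits are taken along a fixed non-principal ultrafilter. Constants such as $c,C,\delta,\tau$ do not depend on the index. All cocycles tend to $A_*$ on the strip, and all phases satisfy $\Im z\to0$ unless we say otherwise. Differences of phases are taken modulo $1$.

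Given a \emph{scale} $\ell\to\infty$, a quantity is \emph{moderate} if its norm is at most $e^{o(\ell)}$. It is \emph{negligible} (written $\negl$) if its norm is at most $e^{-c\ell}$ for some $c>0$. It is a \emph{unit} if it is moderate and not negligible. Moderate numbers modulo negligible ones form a field $\F$. A statement that holds for all sequences of points in a set holds uniformly on that set, as one sees by choosing the worst point for each index.

For a \emph{colour} $k\in\{1,\dots,d\}$ and a \emph{window} $I=[a,b)\subset\Z$, put
$$M_I^k(z)=e^{-|I|L^k}\Lambda^kA_{|I|}(z+a\alpha).$$
Unique ergodicity and subadditivity give, for $|I|=O(\ell)$,
\begin{equation}\label{upper}
\|M^k_I\|\le e^{o(\ell)},\qquad\|\Lambda^2M^k_I\|\le e^{-\gamma|I|+o(\ell)} .
\end{equation}
Derivatives are moderate by Cauchy's estimates. Call $I$ \emph{good} at $z$ for the colour $k$ if $M^k_I(z)$ is a unit, and \emph{bad} otherwise. The following facts follow from \eqref{upper}.

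Subwindows of good windows are good. Goodness is not affected by moving the endpoints by $o(\ell)$, and it persists on a polydisc of small unit radius in the phase and the parameters. On that polydisc, a good window of length $\asymp\ell$ satisfies $M_I^k=u\otimes s+\negl$, with holomorphic units $u,s$. Hence two good windows that overlap in length $\asymp\ell$ have a good union. If $[-N,0)$ and $[0,N')$ are good and $N,N'\asymp\ell$, then
\begin{equation}\label{angle}
M^k_{[-N,N')}=f_k\cdot u\otimes s+\negl,\qquad f_k=\langle s_0,u_0\rangle .
\end{equation}
Here $u_0$ is the output of the first half and $s_0$ is the input of the second. Up to a unit factor and a negligible error, the \emph{angle function} $f_k$ does not depend on $N$ and $N'$.

In the rest of this section the scale is a sequence $q\to\infty$ of denominators of $\alpha$.

\subsection{A lower bound off the real axis}
\begin{lemma}\label{loj}
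There is $C_0=C_0(A_*)$ such that $\|M_I^k(z)\|\ge e^{-o(q)}|\Im z|^{C_0}$ for real $A$ and $|I|\le q/2$.
\end{lemma}
\begin{proof}
Let $I=[0,N)$ and $y=\Im z>0$. Since $\|M^k_I\|\ge e^{-Cq}$, we may assume that $y\ge e^{-cq}$ with $c$ small. The subharmonic function $\phi=\log\|M^k_{[0,2q)}\|$ is $O(q)$, so its Riesz measure $\mu$ on $|\Im w|\le h$ has mass $O(q)$. On the line of height $y_1$,
$$\operatorname{Var}\phi\le Cq+C\int\log^+\frac1{|y_1-\Im w|}\,d\mu(w).$$
By averaging, this is at most $Cq\log(1/y)$ for some $y_1\in[y/2,y]$.

By \eqref{upper}, $\log\|M^k_{[0,n)}(w)\|\ge\phi(w-j\alpha)-o(q)$ for $n\le q$ and $0\le j<q$. The mean of $\phi$ on the line is at least $-o(q)$. Average over $j$ and apply Denjoy--Koksma. We find that on this line all windows of length at most $q$ have norm between $e^{-D}$ and $e^D$, where $D=C\log(1/y)+o(q)$.

Let $\Pi$ be the invariant projection onto the dominant line of $\Lambda^kA$. By \eqref{robust} it is holomorphic for $0<\Im w\le h$. Lemma \ref{ap}, applied to blocks of length $\lfloor q/2\rfloor$, shows that at height $y_1$ its output and input are within $e^{-\gamma q/2+CD}$ of the output of the preceding block and the input of the following block. So $F(w)=M^k_I(w)^{-1}\Pi(w+N\alpha)$ has norm at most $e^{CD}$ there. At height $h$, uniform domination and \eqref{robust} give $\|F\|\le e^{o(q)}$. By the maximum principle, $1\le\|M^k_I(z)F(z)\|\le\|M_I^k(z)\|e^{CD}$.
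\end{proof}

\subsection{Transversality}
\begin{lemma}\label{interp}
Let $N\asymp q$ with $N\le q/4$. Suppose that the real points $c_i+n\alpha$, where $1\le i\le p$ and $|n|\le N$, have non-negligible mutual distances. Let $\xi_{i,n}\in\mathfrak g_\C$ satisfy $\|\xi_{i,n}\|\le e^{-\gamma|n|+o(q)}$, and let $\xi_{1,0}$ be a unit. Then
$$\Phi(W)=\sum_{i,n}\tr\big(\xi_{i,n}W(c_i+n\alpha)\big)$$
is a unit for some real $\mathfrak g$-valued $W$ that is holomorphic and moderate on the strip.
\end{lemma}
\begin{proof}
Choose $W_0$ of norm one with $\tr(\xi_{1,0}W_0)$ a unit. If the claim fails, there is a constant $\eta>0$ such that $|\Phi(e^{2\pi ilx}W_0)|\le e^{-\eta q}$ for all $|l|\le\eta q$. Otherwise a diagonal choice would give a unit value with $l=o(q)$.

Let $m=\lfloor\delta q\rfloor$, and let $x_\nu$ run over the points with $|n|\le m$ other than $c_1$. Put
$$\phi(x)=\cos^{2Km}\pi(x-c_1)\prod_\nu\frac{\sin^2\pi(x-x_\nu)}{\sin^2\pi(c_1-x_\nu)} .$$
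With $r=\|x-c_1\|$, we have $\log\phi\le-cKmr^2+2\sum_\nu\log(1+Cr/\|x_\nu-c_1\|)$. Fix $\rho>0$. By equidistribution, the nodes at distance at least $\rho$ from $c_1$ contribute at most $Cmr\log(C/r)+o(q)$. There are $O(\rho m)$ other nodes, and for each $i$ they are $1/2q$-separated. They contribute at most $C\rho m\log(C/\rho\delta)+o(q)$.

Letting $\rho\to0$, we get $\phi\le e^{\gamma m/2}$ for some $K$ independent of $\delta$. Hence $\Phi(\phi W_0)=\tr(\xi_{1,0}W_0)+\negl$. But for small $\delta$ the degree of $\phi$ is less than $\eta q$, and $|\Phi(\phi W_0)|\le Cqe^{\gamma m/2-\eta q}$ is negligible. This is a contradiction.
\end{proof}

\subsection{Charts}
\begin{definition}
A \emph{chart} at scale $\ell$ is a holomorphic family $A_t$, for $t\in\C^p$ with $\max|t_i|\le r$, together with \emph{centres} $c_1,\dots,c_p\in\R$, each of which has a colour. We require that $r$ is a unit, that $A_t$ is real for real $t$, and that the following hold for all $t$.
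\begin{itemize}
\item[(C1)] If $|I|\le\ell$ and $I$ is bad at $z$ for the colour $k$, then $z+n\alpha-c_i-t_i$ is negligible for some $n\in I$ and some $i$ of colour $k$.
\item[(C2)] At $z=c_i+t_i$, for the colour of $i$, the windows $[-\ell,0)$ and $[0,\ell)$ are good. The angle function is negligible there, and its $z$-derivative is a unit.
\end{itemize}
\end{definition}

\begin{proposition}\label{first}
There is a chart at a scale $\ell\asymp q$, $\ell\le q/10$, with exactly $2\omega^k$ centres of each colour $k$.
\end{proposition}
\begin{proof}
\textbf{Step 1: Finiteness.}
Let $A$ be real. Call $z$ \emph{critical} for the colour $k$ if $[-\tau q,\tau q)$ is bad at $z$ for every $\tau>0$. If $I$ is bad at $z$, then $z+n\alpha$ is critical for some $n\in I$. Otherwise, by compactness, finitely many overlapping good windows would cover $I$. By Lemma \ref{loj}, critical points are real up to a negligible error. Call $z$ and $z'$ equivalent if $z'-z-n\alpha$ is negligible for some $n=o(q)$.

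Take finitely many inequivalent real critical points $c_i$. For each pair $i,j$, at most one $|n|<q/2$ makes $c_i+n\alpha-c_j$ negligible. So we can choose $N=\lfloor\tau q\rfloor$, with $\tau$ small, such that the points $c_i+n\alpha$ with $|n|\le2N$ have non-negligible mutual distances.

Let $\phi_N=\log\|M^k_{[0,N)}\|$, using the Hilbert--Schmidt norm. Its horizontal means are convex in $y$ and equal $2\pi\omega^kN|y|+o(N)$. So its Riesz mass in a slowly shrinking strip is
\begin{equation}\label{mass}
2\omega^kN+o(N).
\end{equation}
Let $c_i$ be critical for $k$, and let $\delta N<n<(1-\delta)N$. On the circle of radius $e^{-cq}$ about $c_i-n\alpha$ we have $\phi_N\le-cq+o(q)$, if $c$ is small. On a circle of small unit radius the mean of $\phi_N$ is at least $-o(q)$, by Lemma \ref{loj}. By Jensen's formula the larger disc has mass at least $1-o(1)$. Hence there are at most $2\omega^k$ classes for the colour $k$.

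Now choose the real sequence $A\to A_*$ so that the total number $p$ of classes is maximal. Let $c_1,\dots,c_p$ be real representatives, and take $N$ as above. At each $c_i$ the windows $[-N,0)$ and $[0,N)$ are good for all colours. Indeed, a bad window stays bad when $\delta q$ sites are removed from both ends, for $\delta$ small, and the shortened windows contain no critical site.

\smallskip\noindent\textbf{Step 2: The flags move freely.}
Put $A_t=A\exp(\sum t_lW_l)$, with finitely many real moderate $W_l$. Work near $(z,t)=(c_i,0)$. Fix the singular flags of the two half-windows of $(c_i,0)$ at the times $-N$ and $N$. Transport them to time $0$ by $A_t$ along the orbit of $z$. This gives isotropic flags $U(z,t)$ and $S(z,t)$, moderate and holomorphic on a polydisc of unit radius. The angle functions $f_k$ are their Pl\"ucker pairings. Taking Taylor coefficients, we obtain a formal map over $\F$ into the variety of pairs of flags.

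We claim that, for suitable $W_l$, the $t$-derivative of this map is transverse to the $G$-orbit, jointly for all $i$. The conormal space of the orbit is the intersection $\mathfrak n(U)\cap\mathfrak n(S)$ of the nilradicals. Lift an element of it to moderate elements $\xi^-\in\mathfrak n(U)$ and $\xi^+\in\mathfrak n(S)$. Its value on the variation $W$ is $\sum_{-N\le n<N}\tr(\xi_nW(c_i+n\alpha))$, where $\xi_n=A_n(c_i)\xi^\pm A_n(c_i)^{-1}$, with the sign $+$ for $n\ge0$.

In orthonormal frames adapted to the transported flags, the cocycle is triangular. Since the half-windows are good, its diagonal products over any $m$ consecutive steps have moduli $e^{mL_j+o(q)}$. So the action on $\mathfrak n(S)$ in forward time, and on $\mathfrak n(U)$ in backward time, is triangular with diagonal products at most $e^{-\gamma m+o(q)}$. Expanding the product gives polynomially many terms, so $\|\xi_n\|\le e^{-\gamma|n|+o(q)}$. By Lemma \ref{interp}, no nonzero element of the sum of the $p$ conormal spaces annihilates all $W$. This sum is finite dimensional, and the claim follows.

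\smallskip\noindent\textbf{Step 3: Critical points are simple.}
Let $f=\prod_kf_k$ near $c_i$. By Lemma \ref{loj}, $f(\cdot,0)$ vanishes over $\F$ to a finite order $\mu\ge1$. By Rouch\'e's theorem, $f(\cdot,t)$ has $\mu$ zeros in a disc of small unit radius $\rho$, provided $|t|$ is less than a much smaller unit.

For real $t$ these zeros are critical points of $A_t$, and zeros coming from different $i$ are inequivalent. Since $p$ is maximal, the $\mu$ zeros are negligibly close to their mean $c_i(t)$. A moderate holomorphic function that is negligible on the real part of its polydisc has negligible Taylor coefficients. Hence in $\F[[z-c_i,t]]$ the series $f$ is an invertible multiple of $(z-c_i(t))^\mu$.

On the other hand, $\prod_kf_k=0$ is a reduced equation of the $G$-invariant divisor of non-transverse pairs of flags. By Step 2 its pull-back $f$ is square-free. So $\mu=1$. In particular $c_i$ has exactly one colour. By Step 2 again, the differentials $dc_i$ are independent over $\F$. Restricting and reparametrizing the family, we get $c_i(t)=c_i+t_i$ on a polydisc of unit radius $r$.

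Put $\ell=\lfloor N/3\rfloor$. Then (C2) holds. For (C1), let $I\subset[0,\ell)$. Suppose that $z+n\alpha$ is $\rho$-close to a centre for some $|n|\le2\ell$. Then (C1) follows from \eqref{angle} and the goodness of the half-windows. For all other $z$ the window $I$ is uniformly good at $t=0$, and it stays good if $r$ is small enough.

\smallskip\noindent\textbf{Step 4: The number of centres.}
Let $p_k$ be the number of centres of colour $k$. We bound the Riesz mass of $\phi_\ell$ from above. Near each point $w=c_i-n\alpha$, with $i$ of colour $k$ and $0\le n<\ell$, formula \eqref{angle} gives $\phi_\ell(z)\ge\log|z-w|-o(q)$ whenever $|z-w|$ is a small unit. By Jensen's formula, a disc about $w$ of sufficiently small unit radius has mass at most $1+o(1)$.

Outside these discs the window is good. There $\Delta\phi_\ell=\Delta\log\|u\|+\Delta\log\|s\|+\negl$, and $u,s$ can be read off from the end blocks of length $m=\lfloor\delta\ell\rfloor$. Hence
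$$\Delta\phi_\ell(z)\le\Delta\phi_m(z)+\Delta\phi_m(z+(\ell-m)\alpha)+\negl .$$
By \eqref{mass}, $2\omega^k\ell\le p_k\ell+O(\delta\ell)$. Together with Step 1 this gives $p_k=2\omega^k$.
\end{proof}

\subsection{Signs}
Call the colour $k$ \emph{isolated} if $\omega^k>0=\omega^{k\pm1}$. Then the plane $E=E_k$ belongs to a dominated splitting. Let $B$ be the matrix of $e^{-L_k}A|_E$ in a real holomorphic frame over $\R$. The matrix $M_I^k$ is the direct sum of a scalar multiple $e^{o(|I|)}B_I$ and an exponentially smaller block. So for this colour we may work with $B_I$.

Orient $E$ over $\R$. Let $\chi_1$ and $\chi_2$ be the signs by which $A$ and the translation $x\mapsto x+1$ act on the orientation. Put $\chi(n,m)=\chi_1^n\chi_2^m$.

The \emph{sign} $\epsilon_i$ of a centre of colour $k$ is the sign of the $x$-derivative of the oriented angle from $\ker s_0$ to $u_0$ at $c_i+t_i$. By (C2) it does not depend on the real parameter $t$. In \eqref{angle}, let $a,b$ be real with $\langle s,a\rangle$ and $\langle b,u\rangle$ units. As $x$ passes the centre, the line $B_I(x)a$ crosses $\ker b$ once. The direction of the crossing is $\epsilon_i$ times the sign of the determinant of the second half-window.

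\begin{lemma}\label{degree}
If $k$ is isolated and $\chi\equiv1$, then the signs of the centres of colour $k$ in Proposition \ref{first} add up to $2\deg A_*|_E$.
\end{lemma}
\begin{proof}
Take the frame periodic, and take $a,b$ real, of norm one and uniformly distributed. Let $Z$ be the number of zeros of $\langle b,B_\ell(x)a\rangle$ on $\T$. Let $\psi(y)$ be the mean of $\log|\langle b,B_\ell a\rangle|$ at height $y>0$. Jensen's formula gives $\pi yZ\le\psi(y)-\psi(0)$. We have $\psi(y)\le2\pi\omega^k\ell y+o(\ell)$ and $\mathbb E\psi(0)\ge-o(\ell)$. So $\mathbb EZ\le2\omega^k\ell+o(\ell)$.

Each point $c_i-n\alpha$ with $\delta\ell<n<(1-\delta)\ell$ gives a crossing of direction $\epsilon_i$ with probability $1-o(1)$. There are $2\omega^k$ centres, so the expected number of other zeros is $O(\delta\ell)$. The signed number of all crossings is $2\ell\deg B$. Now let $\delta\to0$.
\end{proof}

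\section{Moving the critical points into resonance}\label{smove}

\subsection{Long windows}
Fix a chart at scale $\ell$ and a real phase $x$. A \emph{visit} is a pair $(n,i)$ such that $x+n\alpha-c_i$ is negligible.

\begin{lemma}\label{long}
Let $|I|\ge\ell$, with no upper bound. Suppose that, apart from its endpoints, $I$ contains no visit of colour $k$, or exactly one visit $(n,i)$ of colour $k$, at distance at least $\ell$ from the endpoints. Then on a polydisc of unit radius about $(x,0)$ we have, respectively,
$$M^k_I=\varphi\,(u\otimes s+\negl)\quad\text{or}\quad M_I^k=\varphi\,\big((z+n\alpha-c_i-t_i)\,u\otimes s+\negl\big).$$
Here $u$ and $s$ are the output and input of the end blocks, and $\varphi$ is holomorphic and zero-free with $\log|\varphi|=o(|I|)$. All of them are real for real $(z,t)$.
\end{lemma}
\begin{proof}
In the first case, cut $I$ into blocks with lengths in $[\ell/5,\ell/2]$. By (C1), adjacent pairs of blocks are uniformly good, so Lemma \ref{ap} applies. On a small polydisc the directions of $u$ and $s$ are almost constant, so we can use a fixed matrix entry to define $\varphi$. In the second case, apply this on both sides of $n$ and use (C2).
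\end{proof}

\subsection{Repeated returns}
At a Liouville scale an orbit returns close to the same centre many times in a row. The next lemma shows that the long product again has simple, equally spaced zeros.

\begin{lemma}\label{model}
Let $\varepsilon,\hbar\to0^+$ and $m=\lfloor2/\hbar\rfloor$. Let $T(\zeta,t)=\zeta\,e_1e_1^T+O(\varepsilon)$ be holomorphic for $|\zeta|\le4$, $|t|\le2$. Put
$$f(\zeta,t)=e_1^T\,T(\zeta+m\hbar,t)\cdots T(\zeta-m\hbar,t)\,e_1 .$$
Then for $|\zeta|\le\frac12$ and $|t|\le1$,
$$f=e^{\psi}\Big(\sin\frac{\pi(\zeta-\zeta_0)}\hbar+o\big(e^{\pi|\Im(\zeta-\zeta_0)|/\hbar}\big)\Big),$$
where $\psi(\zeta,t)$ and $\zeta_0(t)$ are holomorphic, $\Re\psi=O(m)$ and $\zeta_0=o(1)$.
\end{lemma}
\begin{proof}
For $b$ holomorphic on a disc, the equation
\begin{equation}\label{diff}
\phi(\zeta+\hbar)-\phi(\zeta)=b(\zeta)
\end{equation}
has a solution on any smaller disc that is linear in $b$ and satisfies $\|\phi\|\le Cm\|b\|$. Indeed, Cauchy's formula reduces this to $b=1/(w-\zeta)$. For $\Re w\le0$ take $\phi=\sum_{j\ge0}(b(j\hbar)-b(\zeta+j\hbar))$. For $\Re w>0$ sum in the opposite direction.

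Let $|\zeta|\le5/4$. The first and last $m/4$ factors have $|\zeta+j\hbar|\ge1/5$. So each of these two end products is of rank one up to a relative error $(C\varepsilon)^{m/4}$, with output and input $O(\varepsilon)$-close to $e_1$. Compare $f(\zeta)$ and $f(\zeta+\hbar)$ with the product of all $2m+2$ factors. We get
$$(\zeta-m\hbar)f(\zeta+\hbar)=e^{b(\zeta)}(\zeta+(m+1)\hbar)f(\zeta)+O(C^m\varepsilon^{m/5}),$$
where $b=O(\varepsilon)$ is holomorphic.

The product $f_0=\prod_{|j|\le m}(\zeta+j\hbar)$ satisfies this relation exactly, with $b=0$. By Euler's product, $f_0=\Gamma\sin(\pi\zeta/\hbar)$, where $\Gamma$ is zero-free and $\log|\Gamma|=O(m)$. Let $\phi=o(m)$ solve \eqref{diff}. Then $F=fe^{-\phi}/\Gamma$ satisfies $F(\zeta+\hbar)=-F(\zeta)+O(C^m\varepsilon^{m/5})$. Using \eqref{diff} again, change $F$ by $O(C^m\varepsilon^{m/5})$ so that it is exactly antiperiodic. Thus $F=\sum_{\nu\text{ odd}}F_\nu(t)e^{\pi i\nu\zeta/\hbar}$ on $|\Im\zeta|\le3/4$.

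For $|\Im\zeta|\ge1/2$ all factors preserve a thin cone about $e_1$, so $|f|=|f_0|e^{o(m)}$ and $|F|=e^{\pi|\Im\zeta|/\hbar+o(m)}$. The lines $\Im\zeta=\pm3/4$ give $|F_\nu|\le e^{o(m)-3\pi(|\nu|-1)/4\hbar}$. The lines $\Im\zeta=\pm1/2$ then give $|F_{\pm1}|=e^{o(m)}$.

Define $\zeta_0$ by $e^{2\pi i\zeta_0/\hbar}=-F_{-1}/F_1$ and $|\Re\zeta_0(0)|\le\hbar$. Then $\Im\zeta_0=o(1)$. By the Borel--Carath\'eodory inequality, $\zeta_0=o(1)$ for $|t|\le1$.
\end{proof}

\begin{proposition}\label{step}
Consider a chart at scale $\ell$ and consecutive denominators $q'<Q$. Assume that $q'\ge10\ell$, that $q'$ is moderate, and that $1/Q$ is negligible. Assume also that $c_i+n\alpha-c_j$ is non-negligible for $i\ne j$ and $|n|\le q'$. Then there is a chart with the same centres, colours and signs, whose scale $\ell'$ and radius $r'$ satisfy
$$\ell'=o(Q),\qquad\log Q=o(\ell'),\qquad r'Q\to\infty .$$
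\end{proposition}
\begin{proof}
Let $\theta\equiv q'\alpha\pmod1$ with $|\theta|\asymp1/Q$. By symmetry assume $\theta>0$. Let $R=o(1/q')$ be a sufficiently small unit, and put $\hbar=\theta/R$. Write $z=c_i+t_i+R\zeta$, where $|t|\le2R$.

Apply Lemma \ref{long} to the window of length $q'$ centred at $0$, for the colour of $i$. The pairing $\langle s,u\rangle$ is a unit, because the window around the endpoint is good and $\theta$ is negligible. Conjugate by a frame consisting of $u$ and a basis of $\ker s$. The product over the window becomes a scalar $e^{o(q')}$ times a matrix $T$ as in Lemma \ref{model}.

So the function $f$ of that lemma is an entry of the product over a window of length $(2m+1)q'$, which we call the \emph{passage}. Put $\ell'=\lfloor mq'/2\rfloor\asymp RQq'$. At scale $\ell'$, the accumulated scalar factor and $e^\psi$ are units. By Rouch\'e's theorem $f$ has a simple zero $\zeta_i(t)=o(1)$. It is holomorphic for $|t|\le R$ and real for real $t$. Moreover
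\begin{equation}\label{flow}
|f|\ge e^{-Cm}|\zeta-\zeta_i|\qquad\text{if }|\Re(\zeta-\zeta_i)|\le\hbar/2\text{ and }|\zeta|\le\tfrac12 .
\end{equation}
Take $t_i+R\zeta_i(t)$ as the new parameters. They cover the polydisc of radius $r'=R/4$, and $\ell'$ and $r'$ have the required sizes.

\smallskip\noindent\textbf{The chart axioms.}
Let $|I|\le\ell'$, and consider the sites $n\in I$ with $|z+n\alpha-c_i-t_i|<R^2$ for some $i$. Write the difference of two such sites as $jq'+l$ with $|l|\le q'/2$. Then $|j\theta|\le2R$, so non-resonance forces $l=0$ and the same index $i$. It follows that $|j\theta|\le2R^2$. So these sites lie in one interval of length $o(\ell')$, the \emph{core}.

Windows that avoid the core are good at scale $\ell'$, by the old (C1) and Lemma \ref{ap}. So the half-windows at the new centre are good, and so are both halves of the passage. The outer quarters of the passage multiply $e_1$ by a unit. Hence $f$ is an angle function, and \eqref{flow} gives (C2).

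If $I$ is bad for the colour $k$, then the core has colour $k$ and lies at distance $\asymp\ell'$ from both ends of $I$. Within $o(\ell')$ of the core there is a site at which $|\Re(\zeta-\zeta_i)|\le\hbar/2$. The passage centred at that site contains $I$, so it is bad. By \eqref{flow}, $\zeta-\zeta_i$ is negligible at scale $\ell'$. This is (C1).

\smallskip\noindent\textbf{The signs.}
Let the colour be isolated, so that $T$ can be taken $2\times2$. If $\det T<0$, replacing $\zeta_i$ by $\zeta_i+\hbar$ shifts time by $q'=o(\ell')$. This preserves (C1) and (C2) and reverses the sign. So either sign can be arranged.

Suppose that $\det T>0$, and take $t=0$. As the real variable $\zeta$ increases, the line $T(\zeta)e_1$ crosses $\R e_2$ exactly once, say in direction $\sigma=\pm1$. Lift the projective action continuously to angles in $\R$, so that $T(\zeta)$ maps $[-\frac\pi4,\frac\pi4]$ into itself for $\zeta\le-\sqrt\varepsilon$. For $\zeta\ge\sqrt\varepsilon$ it then maps this interval into its translate by $\sigma\pi$. In between, its displacement is bounded. So the passage sends the angle $0$ to
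$$\sigma\pi\,\#\{|j|\le m:\zeta+j\hbar>0\}+o(m).$$
Therefore some zero $\zeta=o(1)$ of $f$ is a crossing of direction $\sigma$. We choose $\zeta_i$ to be its continuation. The second halves of the short window and of the passage have determinants of the same sign. So the new sign equals the old one.
\end{proof}

\subsection{Prescribing the resonances}
\begin{proposition}\label{final}
Fix distinct numbers $\tau_1,\dots,\tau_p\in[-\frac1{10},\frac1{10}]$. There are denominators $Q$ and a chart at a scale $\ell=o(Q)$, with $\log Q=o(\ell)$, whose centres are
$$c_i=n_i\alpha-m_i,\qquad n_i=\tau_iQ+o(Q).$$
The colours and signs are those of Proposition \ref{first}, and the integer pairs $(n_i,m_i)$ can be prescribed modulo $2$.
\end{proposition}
\begin{proof}
Start from Proposition \ref{first}. We can always recentre a chart at a real $t$ with $|t|\le r/2$. Let $q_1$ be the first denominator exceeding $q^2/r$. We first arrange that
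\begin{equation}\label{stage}
\ell=o(q_1),\qquad\log q_1=o(\ell),\qquad rq_1\to\infty .
\end{equation}
This holds already if $q_1$ is moderate. Otherwise $1/q_1$ is negligible, while the preceding denominator $q'\ge q$ is moderate. By a measure count we can recentre so that $\|c_i+n\alpha-c_j\|\ge cr/q'$ for $i\ne j$ and $|n|\le q'$. Proposition \ref{step} then gives \eqref{stage}.

Now let $Q$ be the first denominator exceeding $q_1^2$, and let $q'$ be the preceding one. Then $q'$ is moderate and $q'\ge q_1$. Choose $n_i=\tau_iQ+O(q_1)$ and $m_i$ with $n_i\alpha-m_i=c_i+O(1/q_1)$. We can adjust the parities by adding the convergent with denominator $q_1$ and the one before it, since they form a basis of $\Z^2$. Recentre at these points. If $Q$ is moderate, we are done.

Otherwise $1/Q$ is negligible and $q'=o(Q)$. For $i\ne j$ and $|n|\le q'$, write $n_i+n-n_j=aq'+l$ with $|l|\le q'/2$. Then $c/q'\le|a|\,\|q'\alpha\|\le1/(3q')$, while $\|l\alpha\|$ is $0$ or at least $1/(2q')$. So $c_i+n\alpha-c_j$ is non-negligible, and Proposition \ref{step} applies.
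\end{proof}

\section{Proof of Theorem \ref{main}}

Item (1) holds on $\mathcal O$ by definition. By symplectic duality, it suffices to prove (2) for $k<d$ and (3) for $k\le d$. If either fails, we construct a zero of an angle function off the real axis, and contradict Lemma \ref{loj}.

\subsection{Two adjacent gaps}
Suppose that $\omega^k>0$ and $\omega^{k+1}>0$ for some $k<d$. These are integers, so there are two centres $c_1,c_3$ of colour $k$ and a centre $c_2$ of colour $k+1$. Fix a small constant $\tau>0$. Apply Proposition \ref{final} with $(\tau_1,\tau_2,\tau_3)=(-\tau,0,\tau)$ and all other $\tau_i\ge1/20$. Units and negligible quantities refer to the scale $\ell$ of this chart. Since $1/Q$ is a unit, the only visits of the phase $0$ with $|n|\le Q/2$ are the pairs $(n_i,i)$.

Put $N=\lfloor Q/40\rfloor$. Let $X$, $H$ and $Y$ be the products of $A_t$ over $[-N,n_1)$, $[n_1,n_3)$ and $[n_3,N)$. Lemma \ref{long} describes all their exterior powers near $(z,t)=0$.

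Order the basis so that the symplectic form is antidiagonal. At the times $-N,n_1,n_3,N$, use the singular frames at $(z,t)=0$ of the first block of $X$, the first block of $H$, the last block of $H$ and the last block of $Y$. Let $\Delta_j$ denote the leading principal minor of order $j$, with $\Delta_0=1$. Let $\rho$ be a sufficiently small unit, and restrict to
$$t_2=\pm\rho/2,\qquad|z|\le\rho/4,\qquad t_3\in[-\rho/8,\rho/8],$$
with all other $t_i=0$.

By Lemma \ref{long}, $H$ has a Gauss decomposition $H=\mathsf L\mathsf D\mathsf U$. The unipotent factors are moderate, and up to a negligible error they are determined by the end blocks. The diagonal entries are $\mathsf D_j=\Delta_j(H)/\Delta_{j-1}(H)$, and $\log|\mathsf D_j|=2\tau QL_j+o(Q)$.

Similarly, $X$ is a moderate symplectic matrix $\tilde X$, representing its output flag, times an upper triangular matrix. The matrix $Y$ is a lower triangular matrix times a moderate symplectic matrix $\tilde Y$. Put $\mathsf X=\mathsf U\tilde X$ and $\mathsf Y=\tilde Y\mathsf L$. Up to a negligible error, these are restrictions of moderate holomorphic maps on a polydisc that is much larger than $\rho$.

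The minors $\Delta_j(\mathsf X)$ and $\Delta_j(\mathsf Y)$ are the angle functions at the sites $n_1$ and $n_3$. They are units for $j=k\pm1$. For $j=k$ they are unit multiples of $z$ and of $z-t_3$, up to a negligible error. Let $K=\{1,\dots,k\}$ and $K'=\{1,\dots,k-1,k+1\}$. The Desnanot--Jacobi identity
$$\Delta_{k-1}\Delta_{k+1}=\Delta_k\Delta_{K',K'}-\Delta_{K,K'}\Delta_{K',K}$$
shows that $\Delta_{K',K}(\mathsf X)$ and $\Delta_{K,K'}(\mathsf Y)$ are units. By Cauchy--Binet and simplicity of the spectrum, $\Delta_k(YHX)$ is a nonvanishing multiple of
\begin{equation}\label{match}
\Delta_k(\mathsf Y)\Delta_k(\mathsf X)+\kappa\,\big(\Delta_{K,K'}(\mathsf Y)\Delta_{K',K}(\mathsf X)+\negl\big),
\end{equation}
where
$$\kappa=\frac{\mathsf D_{k+1}}{\mathsf D_k}=\frac{\Delta_{k-1}(H)\Delta_{k+1}(H)}{\Delta_k(H)^2}.$$

For either choice of $t_2$, the intermediate value theorem gives a real $t_3$ for which $\Delta_k(\mathsf X)$ and $\Delta_k(\mathsf Y)$ vanish at the same real point $z_0$. Then \eqref{match} reads
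$$a(z)(z-z_0)^2+b(z)\kappa(z).$$
The functions $a$ and $b$ are real units, and their signs are the same for both choices of $t_2$. By Lemma \ref{long}, $\Delta_{k-1}(H)$ also has the same sign for both choices. But $\Delta_{k+1}(H)$ contains the factor $z-t_2$, and so it changes sign. Hence we can choose $t_2$ so that $ab\kappa>0$.

The function $\kappa$ is zero-free, and $\log|\kappa|=-2\tau Q(L_k-L_{k+1})+o(Q)$. So $a$, $b$ and $\kappa$ are constant up to factors $1+o(1)$ on any disc of radius $e^{-cQ}$ about $z_0$. By Rouch\'e's theorem, $\Delta_k(YHX)$ has a zero $z_*$ with
$$\Im z_*=|\kappa(z_0)|^{1/2}e^{o(Q)}\ge e^{-C\tau Q}.$$

The two outer windows are good. By \eqref{upper} they are of rank one up to $e^{-\gamma(N-\tau Q)+o(Q)}$. So the vanishing of $\Delta_k(YHX)$ gives $\|M^k_{[-N,N)}(z_*)\|\le e^{-\gamma N/2}$. The cocycle $A_t$ is real, and Lemma \ref{loj} at the scale $Q$ gives the lower bound $e^{-CC_0\tau Q-o(Q)}$. The constants $C$ and $C_0$ do not depend on $\tau$, so for small $\tau$ this is a contradiction. Hence $\omega^k\omega^{k+1}=0$, and Theorem \ref{ajs} gives the dominated splitting in (2).

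\subsection{An isolated gap}
Let $\omega^k>0$. By (2), the colour $k$ is isolated. Suppose that $\chi\not\equiv1$, or that two centres of colour $k$ have different signs. Then we can choose centres $c_1,c_3$ of colour $k$, and parities in Proposition \ref{final}, such that
\begin{equation}\label{sign}
\epsilon_1\epsilon_3\,\chi(n_3-n_1,m_3-m_1)=-1 .
\end{equation}
Take $\tau_1=-\tau$, $\tau_3=\tau$ and all other $\tau_i\ge1/20$. Repeat the computation above for the $2\times2$ cocycle $B$, with positively oriented frames at $c_1$ and $c_3$. Expression \eqref{match} becomes $\mathsf Y_{11}\mathsf X_{11}+\kappa\,\mathsf Y_{12}\mathsf X_{21}$.

The sign of $\kappa$ is that of $\det H$, which is $\chi(n_3-n_1,m_3-m_1)$. By the definition of the signs, the derivatives of $\mathsf X_{11}/\mathsf X_{21}$ and $\mathsf Y_{11}/\mathsf Y_{12}$ have the signs $-\epsilon_1$ and $\epsilon_3$. So \eqref{sign} says that $ab\kappa>0$, and we reach the same contradiction.

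Thus $\chi\equiv1$, which means that $E_k$ is orientable and $A_*$ preserves its orientation. Moreover all $2\omega^k$ signs agree. Lemma \ref{degree} gives $\omega^k=|\deg A_*|_{E_k}|$. This proves (3).\qed

\begin{thebibliography}{99}
\bibitem{A09} A. Avila, Density of positive Lyapunov exponents for quasiperiodic $\SL(2,\R)$-cocycles in arbitrary dimension, J. Mod. Dyn. 3 (2009), 631--636.
\bibitem{A15} A. Avila, Global theory of one-frequency Schr\"odinger operators, Acta Math. 215 (2015), 1--54.
\bibitem{AJS} A. Avila, S. Jitomirskaya and C. Sadel, Complex one-frequency cocycles, J. Eur. Math. Soc. 16 (2014), 1915--1935.
\bibitem{AK} A. Avila and R. Krikorian, Monotonic cocycles, Invent. Math. 202 (2015), 271--331.
\bibitem{BNR} A. Beauville, M. S. Narasimhan and S. Ramanan, Spectral curves and the generalised theta divisor, J. Reine Angew. Math. 398 (1989), 169--179.
\bibitem{Bo} J. Bochi, Cocycles of isometries and denseness of domination, arXiv:1408.3859.
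\bibitem{BV} J. Bochi and M. Viana, The Lyapunov exponents of generic volume-preserving and symplectic maps, Ann. of Math. 161 (2005), 1423--1485.
\bibitem{CM} R. Cluckers and D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, Duke Math. J. 156 (2011), 311--348.
\bibitem{DMM} L. van den Dries, A. Macintyre and D. Marker, The elementary theory of restricted analytic fields with exponentiation, Ann. of Math. 140 (1994), 183--205.
\bibitem{DK} P. Duarte and S. Klein, Lyapunov exponents of linear cocycles, Atlantis Press, 2016.
\bibitem{EP} C. Elliott and V. Pestun, Multiplicative Hitchin systems and supersymmetric gauge theory, arXiv:1812.05516.
\bibitem{GJY} L. Ge, S. Jitomirskaya and J. You, The supercritical Ten Martini Problem, arXiv:2611.13068.
\bibitem{GM} I. Gol'dsheid and G. Margulis, Lyapunov indices of a product of random matrices, Russian Math. Surveys 44 (1989), 11--71.
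\bibitem{GS01} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001), 155--203.
\bibitem{GS11} M. Goldstein and W. Schlag, On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations, Ann. of Math. 173 (2011), 337--475.
\bibitem{Gr} P. Griffiths, Linearizing flows and a cohomological interpretation of Lax equations, Amer. J. Math. 107 (1985), 1445--1484.
\bibitem{HS} R. Han and W. Schlag, Avila's acceleration via zeros of determinants, and applications to Schr\"odinger cocycles, arXiv:2212.05988.
\bibitem{Ha} R. Hardt, Semi-algebraic local-triviality in semi-algebraic mappings, Amer. J. Math. 102 (1980), 291--302.
\bibitem{HM} J. Hurtubise and E. Markman, Elliptic Sklyanin integrable systems for arbitrary reductive groups, Adv. Theor. Math. Phys. 6 (2002), 873--978.
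\bibitem{WXZ} D. Wang, D. Xu and Q. Zhou, Hyperbolicity for one-frequency analytic quasi-periodic (Hermitian)-symplectic cocycles, arXiv:2503.15281.
\bibitem{WX} Y. Wang and J. Xu, Genericity and prevalence of Cantor spectrum for all irrational frequencies and nonzero couplings, arXiv:2612.47988.
\bibitem{XX} X. Xia and J. Xu, Minimal acceleration and the topology of premonotonic cocycles, arXiv:2610.37479.
\bibitem{Xu} D. Xu, Density of positive Lyapunov exponents for symplectic cocycles, J. Eur. Math. Soc. 21 (2019), 3143--3190.
\end{thebibliography}
\end{document}
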